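# Mean ergodicity does not characterize reflexivity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a separable non-reflexive Banach space on which every power bounded operator is mean ergodic, and even uniformly mean ergodic. This answers negatively the converse problem for the mean ergodic theorem, which goes back to Sucheston and which Fonf, Lin and Wojtaszczyk solved positively for spaces with a basis. The space can have codimension one in its bidual. It can also be far from reflexive: every separable Banach space not containing $\ell_1$ is a quotient of such a space.

## 1. Introduction

Scalars are $\mathbb K=\mathbb R$ or $\mathbb C$, and operators are linear and continuous. An operator $T$ on a Fréchet space is *power bounded* if its powers are equicontinuous. It is *mean ergodic* if the averages
$$T_{[n]}=\frac1n\sum_{k=1}^nT^k$$
converge pointwise. It is *uniformly mean ergodic* if they converge uniformly on bounded sets.

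On a reflexive Banach space every power bounded operator is mean ergodic (Lorch [17]). This theorem and its locally convex versions are a main reason for studying power boundedness of concrete operators, as in the work of Asensio, Jordá and Kalmes on the Schwartz space [7]. The question of the converse goes back to Sucheston [18].

**Problem.** If every power bounded operator on a Banach space $X$ is mean ergodic, must $X$ be reflexive?

### Previous results

Emel'yanov [10] gave a positive answer for Banach lattices. Fonf, Lin and Wojtaszczyk [12] proved the following for a Banach space $X$ **with a Schauder basis**.

1. $X$ is reflexive if and only if every power bounded operator is mean ergodic.
2. $X$ is finite-dimensional if and only if every power bounded operator is uniformly mean ergodic.
3. $\dim X^{**}/X\le1$ if and only if, for every power bounded $T$, either $T$ or $T^*$ is mean ergodic.

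Albanese, Bonet and Ricker [1] proved that a Fréchet space with a basis is reflexive (respectively Montel) if and only if every power bounded operator is mean ergodic (respectively uniformly mean ergodic). Fréchet lattices were treated in [8].

For contractions in place of power bounded operators, the answer is negative [13]. The examples in [13] have bases, so they carry power bounded operators that are not mean ergodic.

Statement 1 is sometimes quoted without the basis hypothesis, for instance in the introduction of [7]. To our knowledge the general case has remained open. We show that it is false.

### New results

**Theorem A.** *Let $E$ be a separable Banach space containing no isomorphic copy of $\ell_1$. There is a separable infinite-dimensional Banach space $X$, having $E$ as a quotient, with the following properties.*

*(a) Every power bounded operator on $X$ is uniformly mean ergodic. The same holds on $X\times M$ for every Fréchet–Montel space $M$.*

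*(b) If $\dim E=d<\infty$, then $\dim X^{**}/X=d$.*

*(c) Every $T\in\mathcal L(X)$ has the form $\lambda(T)\mathrm{Id}+S$ with $S$ strictly singular, and $\lambda$ is continuous on bounded sets for the weak operator topology.*

**Corollary B.**

*(i) For every integer $d\ge0$ there is a separable infinite-dimensional Banach space $X$ with $\dim X^{**}/X=d$ such that every power bounded operator on each of $X,X^*,X^{**},\dots$ is uniformly mean ergodic. Thus statements 1, 2 and 3 all fail without a basis.*

*(ii) There is a separable Banach space with non-separable dual on which every power bounded operator is uniformly mean ergodic.*

*(iii) There is a non-normable, non-reflexive Fréchet space, of the form $X\times\mathscr S(\mathbb R^n)$, on which every power bounded operator is uniformly mean ergodic.*

Some restriction on $E$ is necessary. If $\ell_1$ is a quotient of $X$, then it is complemented in $X$, and the shift on $\ell_1$ yields a power bounded operator on $X$ that is not mean ergodic.

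### Method and credits

The key is the continuity in (c). If $T$ is power bounded and $\lambda(T)\neq1$, then $\mathrm{Id}-T$ is Fredholm. If $\lambda(T)=1$, we take a coordinatewise limit $P_0$ of the averages $T_{[n]}$. Continuity gives $\lambda(P_0)=1$, so $P_0$ has finite-dimensional kernel. Since $P_0(\mathrm{Id}-T)=0$, the operator $\mathrm{Id}-T$ has finite rank. In both cases $T$ is uniformly mean ergodic.

Sections 2–4 construct an ambient space $Z$ with few operators. They adapt the method of Gowers and Maurey [14], in the mixed Tsirelson form of Argyros and Deliyanni [5]. Prescribing a quotient not containing $\ell_1$ in such a construction is an idea of Argyros and Tolias [6]. We need a precise form of the few-operators property, so we give full proofs.

Section 5 finds a subspace $X\subset Z$ on which $\lambda$ is a uniform limit of finite traces. It uses Enflo's trace method [11] and a variant of Szankowski's vectors [19]. Earlier, Allexandrov, Kutzarova and Plichko [2] combined the Gowers–Maurey space with the failure of an approximation property to obtain a separable space without a Schauder decomposition.

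We use the following standard facts [16, Section 2.c].

**(K)** The strictly singular operators form an operator ideal containing the compact operators. If $U$ has closed range and finite-dimensional kernel and $S$ is strictly singular, then $U+S$ has closed range, finite-dimensional kernel, and the same index as $U$.

## 2. The ambient space

### Families of finite sets

For sets of integers, $A<B$ means $\max A<\min B$. For nonzero finitely supported sequences, $x<y$ means $\operatorname{supp}x<\operatorname{supp}y$. A *block sequence* is a sequence $x_1<x_2<\cdots$ in $c_{00}$. For an interval $J$, the restriction of $x$ to $J$ is written $Jx$.

A family $\mathcal F$ of finite subsets of $\mathbb N$ is *regular* if it contains all singletons, is closed under subsets, is compact in $\{0,1\}^{\mathbb N}$, and is *spreading*. Spreading means that if $\{a_1<\dots<a_d\}\in\mathcal F$, $b_1<\dots<b_d$ and $b_i\ge a_i$, then $\{b_1,\dots,b_d\}\in\mathcal F$. A family closed under subsets is compact exactly when no infinite set has all its finite subsets in the family.

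If $\mathcal F,\mathcal G$ are regular, so are $\mathcal F\cup\mathcal G$ and
$$\mathcal F[\mathcal G]=\{A_1\cup\dots\cup A_d:\ A_1<\dots<A_d\text{ in }\mathcal G,\ \{\min A_r\}_{r\le d}\in\mathcal F\}.$$
The latter contains both $\mathcal F$ and $\mathcal G$. Let $\mathcal F^0$ consist of the sets with at most one element, and put $\mathcal F^{\ell+1}=\mathcal F[\mathcal F^\ell]$. A sequence $x_1<\dots<x_d$ is *$\mathcal F$-admissible* if $\{\min\operatorname{supp}x_r\}_{r\le d}\in\mathcal F$.

**Lemma 1.** *Let $\mathcal G$ be regular and $0<\varepsilon<1$. There is a regular $\mathcal H$ such that every infinite subset of $\mathbb N$ carries a probability vector $c$ with $\operatorname{supp}c\in\mathcal H$ and $c(A)\le\varepsilon$ for all $A\in\mathcal G$.*

*Proof.* The functions $A\mapsto1_A(t)$ tend to zero pointwise on $\mathcal G$ as $t\to\infty$, hence weakly in $C(\mathcal G)$. By Mazur's theorem, every infinite set carries a finitely supported probability vector $c$ with $c(A)\le\varepsilon$ for all $A\in\mathcal G$. (This is Pták's lemma.)

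Let $\mathcal H_0$ be the family of finite sets carrying no such vector. It contains the singletons, is closed under subsets, and is spreading because $\mathcal G$ is. It is compact by the first paragraph. Put $\mathcal H=\{A\cup B:A\in\mathcal H_0,\ |B|\le1\}$. For any infinite set, its shortest initial segment outside $\mathcal H_0$ belongs to $\mathcal H$. ∎

Fix $E$ as in Theorem A. We use Bourgain's $\ell_1$-index theorem [9] in the following form.

**(B)** There is a regular family $\mathcal F_0$ for which no bounded sequence $(y_k)$ in $E$ and no $\eta>0$ satisfy
$$\Big\|\sum_{k\in A}\alpha_ky_k\Big\|\ge\eta\sum_{k\in A}|\alpha_k|\qquad\text{for all }A\in\mathcal F_0\text{ and all scalars }\alpha_k.$$

Indeed, for each rational $\eta>0$, the finite sequences in the unit ball $B_E$ with this lower estimate form a closed well-founded tree, which has countable height. The Schreier families [3] are regular and have arbitrarily large countable height.

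Enlarge $\mathcal F_0$ so that it contains every set $A$ with $|A|\le\min A$. Put
$$m_1=2,\qquad m_{j+1}=m_j^2=2^{2^j}.$$
For $j\ge1$ define recursively:

- $\mathcal G_j=\mathcal F_{j-1}^{\,2^j+1}$;
- $\mathcal H_j$ is given by Lemma 1 for $\mathcal G_j$ and $\varepsilon=m_j^{-2}$;
- $\mathcal F_j=\mathcal F_{j-1}\cup\mathcal H_j^{\,2^j}$.

### The norm

Let $(\xi_n)$ list a countable dense subset of $B_E$, each element infinitely often. Define $q:c_{00}\to E$ by $qe_n=\xi_n$. Let $D$ be the set of scalars of modulus at most one with rational real and imaginary parts. Choose a countable 1-norming set $\Phi\subset B_{E^*}$ with $D\Phi\subset\Phi$, and put
$$W_0=\{\theta e_n^*:\theta\in D,\ n\in\mathbb N\}\cup\Big\{\sum_{n\in J}\phi(\xi_n)e_n^*:\phi\in\Phi,\ J\text{ a finite interval}\Big\}.$$

Let $Q$ be the rational linear span of $W_0$. It is countable. Fix an injection $\sigma$ from the nonempty finite sequences in $Q\times\mathbb N$ into $4\mathbb N$ such that $\sigma((g_s,j_s)_{s\le r})>j_r$.

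Let $W$ and $W_j$ $(j\ge1)$ be the smallest subsets of $Q$ satisfying the following rules.

- $W$ contains all rational convex combinations of elements of $\bigcup_{j\ge0}W_j$.
- If $j$ is even and $f_1<\dots<f_d$ in $W$ is $\mathcal F_j$-admissible $(d\ge0)$, then $m_j^{-1}\sum_rf_r\in W_j$.
- If $p$ is odd, $(g_r,j_r)_{r\le d}$ is special with $j_1>p$, and $(g_r)_{r\in A}$ is an $\mathcal F_p$-admissible subsequence, then $\theta m_p^{-1}J\sum_{r\in A}g_r\in W_p$ for every $\theta\in D$ and every interval $J$.

Here a finite or infinite sequence $(g_r,j_r)$ is *special* if
$$g_1<g_2<\cdots,\qquad g_r\in W_{j_r},\qquad j_1\equiv2\pmod 4,\qquad j_{r+1}=\sigma((g_s,j_s)_{s\le r}).$$
Its indices $j_r$ are even and strictly increasing. For two special sequences $(g_r,j_r)$ and $(h_s,i_s)$, the choice of $\sigma$ gives
$$i_s=j_r\quad\Longrightarrow\quad s=r\ \text{ and }\ (h_t,i_t)=(g_t,j_t)\text{ for all }t<r.\tag{1}$$

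By induction on the construction, $W$ and all $W_j$ are closed under restriction to intervals and multiplication by $D$. The coordinates of elements of $W$ have modulus at most one. For $j\ge1$, each element of $W_j$ is $m_j^{-1}$ times the sum of an $\mathcal F_j$-admissible sequence in $W$.

For $x\in c_{00}$ set
$$\|x\|_{(j)}=\sup_{f\in W_j}|f(x)|,\qquad\|x\|=\sup_{f\in W}|f(x)|=\sup_{j\ge0}\|x\|_{(j)},$$
and let $Z$ be the completion. Then $(e_n)$ is a normalized basis of $Z$, and $\|Jx\|\le\|x\|$ for every interval $J$. The map $q$ extends to $Z$ with $\|q\|\le1$.

The rule for even indices gives
$$\Big\|\sum_rx_r\Big\|\ge\frac1{m_j}\sum_r\|x_r\|\qquad\text{if $j\ge2$ is even and $(x_r)$ is $\mathcal F_j$-admissible.}\tag{2}$$
In particular, (2) holds with constant $1/m_2=1/4$ for any $N$ successive vectors supported in $[N,\infty)$. Hence the basis is boundedly complete. Consequently:

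**(Z1)** A coordinatewise limit of vectors of norm at most $C$ belongs to $Z$ and has norm at most $C$.

For a finite interval $J$, the closure of $\{Jf:f\in W\}$ is absolutely convex and norms the finite-dimensional space $JZ$. The bipolar theorem gives:

**(Z2)** Every functional of norm at most one supported in $J$ is a limit of elements of $W$ supported in $J$.

## 3. Estimates for averages

*Markers* for a block sequence $(x_k)$ are integers $t_1<t_2<\cdots$ with $\operatorname{supp}x_k\subset[t_k,t_{k+1})$. Unless stated otherwise, $t_k=\min\operatorname{supp}x_k$.

Given finitely supported coefficients $c_k\ge0$, write $c(A)=\sum_{k\in A}c_k$. For an interval $I\subset\mathbb N$ of indices, put
$$x_I=\sum_{k\in I}c_kx_k,\qquad c_I^*=\max_{k\in I}c_k,\qquad[I]_{\mathcal F}=\max\{c(A):A\subset I,\ \{t_k\}_{k\in A}\in\mathcal F\}.$$
All three are zero if $I$ is empty. Note that $c_I^*=[I]_{\mathcal F^0}\le[I]_{\mathcal F}$.

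A convex combination $\sum c_kx_k$ is a *$j$-average* if
$$\{t_k:c_k>0\}\in\mathcal H_j\qquad\text{and}\qquad[\mathbb N]_{\mathcal G_j}\le m_j^{-2}.$$
By Lemma 1, every tail of a marked block sequence has a $j$-average, for every $j\geq1$.

**Lemma 2.** *Suppose $\|x_k\|\le1$. Let $f=m^{-1}\sum_{r\le d}f_r$ have norm at most one, where $(f_r)$ is $\mathcal F$-admissible. Every interval $I$ contains disjoint intervals $I_1,\dots,I_d$, possibly empty, such that*
$$|f(x_I)|\le\frac1m\sum_r|f_r(x_{I_r})|+2[I]_{\mathcal F},\qquad\sum_r[I_r]_{\mathcal G}\le[I]_{\mathcal F[\mathcal G]}\ \text{ for all regular }\mathcal G.$$

*Proof.* Put $a_r=\min\operatorname{supp}f_r$ and $a_{d+1}=\infty$. Let
$$I_r=\{k\in I:[t_k,t_{k+1})\subset[a_r,a_{r+1})\}.$$
For $k\in I_r$ we have $f(x_k)=f_r(x_k)/m$. The second inequality holds because $\mathcal F$ is spreading and closed under subsets.

Let $k_1<k_2<\cdots$ be the remaining indices in $I$ with $f(x_k)\ne0$. Each open interval $(t_{k_i},t_{k_i+1})$ contains some $a_r$. By spreading, $\{t_{k_2},t_{k_3},\dots\}\in\mathcal F$. So these indices, together with $k_1$, contribute at most $2[I]_{\mathcal F}$. ∎

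In particular, a $j$-average $x$ of vectors of norm at most one satisfies
$$\|x\|_{(i)}\le m_i^{-1}+2m_j^{-2}\le2/m_i\qquad(1\le i<j).\tag{3}$$

**Lemma 3.** *Suppose $\|x_k\|\le1$ and $\sum_k\|qx_k\|\le1$. Let $x=\sum c_kx_k$ be a $j$-average, and let $\delta\ge m_j^{-2}$. Assume that*
$$\|x_I\|_{(i)}\le\delta c(I)+4c_I^*\qquad\text{for all }i\ge j\text{ and all intervals }I.$$
*Then $\|x\|\le5\delta$, and $\|x\|_{(i)}\le\delta/m_i+4m_j^{-2}$ for $1\le i<j$.*

*Proof.* Put $\mathcal F=\mathcal F_{j-1}$ and $\delta_\ell=\max(\delta,2^{-\ell})$. We prove by induction on $\ell$ that
$$\|x_I\|\le\delta_\ell c(I)+4[I]_{\mathcal F^\ell}\qquad\text{for all intervals }I.\tag{4}$$
For $\ell=0$ this is the triangle inequality. Assume (4) for $\ell$. For $1\le i<j$, Lemma 2 and $m_i\ge2$ give
$$\|x_I\|_{(i)}\le\frac{\delta_\ell c(I)+4[I]_{\mathcal F^{\ell+1}}}{m_i}+2[I]_{\mathcal F}\le\frac{\delta_\ell}{m_i}c(I)+4[I]_{\mathcal F^{\ell+1}},\tag{5}$$
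and $\delta_\ell/m_i\le\delta_{\ell+1}$. The indices $i\ge j$ are covered by the hypothesis.

For $i=0$, note that for any interval $J$ we have $Jx_k\in\{0,x_k\}$ for all but at most two $k$. Hence
$$\|x_I\|_{(0)}\le c_I^*\Big(2+\sum_k\|qx_k\|\Big)\le3c_I^*.$$
This proves (4) for $\ell+1$.

Now take $\ell=2^j$ and $I=\mathbb N$ in (4) and (5). Then $\delta_\ell=\delta$ and $[\mathbb N]_{\mathcal F^{\ell+1}}\le m_j^{-2}$, which gives both conclusions. ∎

Call a block sequence *rapidly increasing* (a RIS) if
$$\|x_k\|\le1,\qquad\sum_k\|qx_k\|\le1,\qquad\sum_k\big(\|x_k\|_{(i)}-1/m_i\big)^+\le2\quad\text{for every }i\ge1.$$
A *$j$-vector* is $m_j$ times a $j$-average of a RIS, taken with respect to any markers.

**Lemma 4.** *Let $y$ be a $j$-vector.*

*(a) $\|y\|\le5$.*

*(b) $\|y\|_{(i)}\le3/\min(m_i,m_j)$ for $i\ge1$, $i\ne j$.*

*(c) Let $p<j$, and let $f=m_p^{-1}\sum_sh_s$ have norm at most one, where $(h_s)$ is an $\mathcal F_p$-admissible sequence in $\bigcup_{i>j}W_i$. Then $|f(y)|\le4/m_j$.*

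*Proof.* Write $y=m_jx$ with $x=\sum c_kx_k$. The RIS condition gives
$$\|x_I\|_{(i)}\le c(I)/m_i+2c_I^*\qquad(i\ge1).\tag{6}$$
Lemma 3 with $\delta=1/m_j$ gives (a). It also gives $\|y\|_{(i)}\le1/m_i+4/m_j\le3/m_i$ for $i<j$. For $i>j$, (6) gives $\|x\|_{(i)}\le3m_j^{-2}$. This proves (b).

For (c), Lemma 2 and (6) give
$$|f(x)|\le\frac12\sum_s\big(m_j^{-2}c(I_s)+2c_{I_s}^*\big)+2[\mathbb N]_{\mathcal F_p}\le\tfrac12m_j^{-2}+3[\mathbb N]_{\mathcal F_p}\le4m_j^{-2}.\qquad∎$$

**Lemma 5.** *Let $p$ be odd, and let $(g_r,j_r)_{r\ge1}$ be special with $j_1>p$. For each $r$ let $y_r$ be a $j_r$-vector. Suppose that $g_r$ and $y_r$ are supported in $[\tau_r,\tau_{r+1})$, and that*
$$\|qy_r\|\le2^{-r},\qquad|g_r(y_r)|\le2^{-r}.$$
*Then every $p$-average $\sum c_ry_r$ with markers $(\tau_r)$ has norm at most $50m_p^{-2}$.*

*Proof.* It suffices to show that
$$\|y_I\|_{(i)}\le7m_p^{-2}c(I)+8c_I^*\qquad\text{for all }i\ge p\text{ and all intervals }I.\tag{7}$$
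Lemma 3 then applies to $(y_r/5)$ with $j=p$ and $\delta=2m_p^{-2}$.

Let $i>p$. By Lemma 4(b), $\|y_r\|_{(i)}\le3m_p^{-2}$ unless $j_r=i$. The exception occurs for at most one $r$, and then $\|y_r\|\le5$. So (7) holds.

Let $i=p$. Take $f=\theta m_p^{-1}J\sum_{s\in A}h_s\in W_p$, where $(h_s,i_s)$ is a finite special sequence with $i_1>p$. For each $r$, split $f(y_r)$ into three groups of terms.

- By Lemma 4(b), the terms with $i_s<j_r$ contribute at most $\frac12\sum_{l>p}3/m_l\le3m_p^{-2}$.
- The terms with $i_s>j_r$ together form an element of $W_p$. By Lemma 4(c), they contribute at most $4/m_{j_r}\le4m_p^{-2}$.
- By (1), a term with $i_s=j_r$ has $s=r$.

If terms of the third kind occur, let $r_0$ be the largest $r$ with $i_r=j_r$. By (1), $h_r=g_r$ for $r<r_0$. Hence $|(Jh_r)(y_r)|\le2^{-r}$ for all $r<r_0$, except for at most two indices at which $J$ cuts $g_r$. For those two indices and for $r_0$ we use the bound $5$. So the terms of the third kind contribute at most $\frac12(1+15)c_I^*$ to $|f(y_I)|$. This proves (7). ∎

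Call a block sequence $(x_k)$ *flat* if it is bounded, $qx_k\to0$, and
$$\sup_{i\ge1}\ \limsup_{k\to\infty}\ m_i\|x_k\|_{(i)}<\infty.$$

**Lemma 6.**

*(a) Every flat sequence has a subsequence that is a constant multiple of a RIS.*

*(b) Every bounded block sequence $(x_k)$ with $qx_k\to0$ is weakly null.*

*(c) The linear span of every block sequence contains a normalized flat sequence.*

*Proof.* (a) Scale so that $\|x_k\|\le1$ and $\limsup_km_i\|x_k\|_{(i)}<1$ for all $i\geq1$. For fixed $x\in c_{00}$ we have $\|x\|_{(i)}\le\|x\|_{\ell_1}/m_i\to0$ as $i\to\infty$. So we can choose alternately integers $i_1<i_2<\cdots$ and the terms of a subsequence such that $\|qx_k\|\le2^{-k}$ and
$$\|x_k\|_{(i)}\le1/m_i\quad(1\le i\le i_k),\qquad\|x_k\|_{(i)}\le2^{-k}\quad(i>i_{k+1}).$$
For given $i$, at most one $k$ satisfies $i_k<i\le i_{k+1}$. Hence the subsequence is a RIS.

(b) Otherwise, after passing to a subsequence, some $\phi\in Z^*$ satisfies $\operatorname{Re}\phi(x_k)\ge1$ for all $k$. Choose successive vectors $x_j'$, where $x_j'$ is a $j$-average of $(x_k)$. By (3), $(x_j')$ is flat. By (a) and Lemma 4(a), it has convex combinations of arbitrarily small norm. This contradicts $\operatorname{Re}\phi(x_j')\ge1$.

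(c) The map $q$ is not bounded below on the span of any normalized block sequence $(x_k)$. Indeed, $(x_k)_{k\in A}$ is $\mathcal F_2$-admissible for every $A\in\mathcal F_0$, so otherwise (2) would show that $(qx_k)$ violates (B). Therefore the given span contains a normalized block sequence $(b_k)$ with $\|qb_k\|\le2^{-k}$. A unit vector $x$ in $B_N=\operatorname{span}\{b_k:k\ge N\}$ has coefficients of modulus at most one, so $\|qx\|\le2^{1-N}$.

Fix $N$ and an even $j$. We claim that some $j$-average of some normalized block sequence in $B_N$ has norm at least $1/2$. We use James's blocking argument.

Suppose the claim fails. Starting from $(b_k)_{k\ge N}$, form a sequence of successive $j$-averages and normalize them. Perform this step $2^j$ times. Each normalization multiplies the coefficients by more than $2$. We obtain a unit vector $\sum\alpha_kb_k$ with $\alpha_k\ge0$ and $\sum\alpha_k\ge2^{2^j}=m_j^2$. Its nonzero terms are $\mathcal H_j^{\,2^j}$-admissible, hence $\mathcal F_j$-admissible. By (2) its norm is at least $m_j$, a contradiction.

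By the claim and (3), $B_N$ contains a unit vector $x$ with $\|x\|_{(i)}\le4/m_i$ for $1\le i<j$. Choose such vectors successively, with $N,j\to\infty$. ∎

## 4. Operators on subspaces of $Z$

**Proposition 7.** *Let $X\subset Z$ be a closed infinite-dimensional subspace in which $X\cap c_{00}$ is dense, and let $\iota:X\to Z$ be the inclusion. For every operator $T:X\to Z$ there is a scalar $\lambda(T)$ such that*
$$\|Tx_k-\lambda(T)x_k\|\to0\qquad\text{for every flat sequence $(x_k)$ in }X.\tag{8}$$
*Moreover, $T-\lambda(T)\iota$ is strictly singular.*

*Proof.* **Step 1: $\operatorname{dist}(Tx_k,\mathbb Kx_k)\to0$ for every flat sequence in $X$.**

Suppose not. By Lemma 6(a) there are $\varepsilon>0$ and a RIS $(x_k)$ in $X$ with $\operatorname{dist}(Tx_k,\mathbb Kx_k)>2\varepsilon$. By Lemma 6(b), $(Tx_k)$ is weakly null. Passing to a subsequence, we can choose markers $(t_k)$ such that, with $J_k=[t_k,t_{k+1})$ and $x_k'=J_kTx_k$,
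$$\|Tx_k-x_k'\|\to0,\qquad\operatorname{dist}(x_k',\mathbb Kx_k)>\varepsilon.$$
By the Hahn–Banach theorem and (Z2), there are $f_k\in W$ supported in $J_k$ with $\operatorname{Re}f_k(x_k')>\varepsilon$ and $f_k(x_k)\to0$.

For even $j$, take a $j$-average $\sum c_kx_k$ of a tail of the sequence, with markers $(t_k)$. Put
$$y=m_j\sum c_kx_k,\qquad y'=m_j\sum c_kx_k',\qquad g=m_j^{-1}\sum_{c_k>0}f_k.$$
Then $y\in X$ is a $j$-vector, $g\in W_j$ because $\mathcal H_j\subset\mathcal F_j$, and $\operatorname{Re}g(y')>\varepsilon$. For fixed $j$, the quantities $|g(y)|$, $\|qy\|$ and $\|Ty-y'\|$ are as small as we wish if the tail starts late enough.

Fix an odd $p$, and choose $j_1>p$ with $j_1\equiv2\pmod4$. Apply this construction repeatedly, letting $\sigma$ determine each next index. We obtain $g_r,j_r,y_r,\tau_r$ as in Lemma 5, together with vectors $y_r'$ supported in $[\tau_r,\tau_{r+1})$, such that
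$$\operatorname{Re}g_r(y_r')>\varepsilon,\qquad\|Ty_r-y_r'\|\le m_p^{-2}.$$
Let $\sum c_ry_r$ be a $p$-average with markers $(\tau_r)$. Then $f=m_p^{-1}\sum_{c_r>0}g_r$ belongs to $W_p$. By Lemma 5,
$$\frac{\varepsilon}{m_p}\le\operatorname{Re}f\Big(\sum c_ry_r'\Big)\le\Big\|T\sum c_ry_r\Big\|+m_p^{-2}\le\frac{50\|T\|+1}{m_p^2}.$$
This is false for large $p$.

**Step 2: one scalar works for all flat sequences.**

The infinite-dimensional space $X\cap c_{00}$ contains a block sequence. By Lemma 6(c) it contains a normalized flat sequence $(x_k)$. By Step 1 we may pass to a subsequence such that $Tx_k-\lambda x_k\to0$ for some scalar $\lambda$.

Suppose (8) fails, with this $\lambda$, for a flat sequence $(y_k)$ in $X$. After passing to a subsequence, $\inf\|y_k\|>0$ and $Ty_k-\mu y_k\to0$ for some $\mu\ne\lambda$. We may also assume $x_1<y_1<x_2<y_2<\cdots$. Then $(x_k+y_k)$ is flat, so Step 1 gives scalars $\nu_k$ with
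$$(\lambda-\nu_k)x_k+(\mu-\nu_k)y_k\to0.$$
Restricting to intervals gives both $\nu_k\to\lambda$ and $\nu_k\to\mu$, a contradiction.

**Step 3: strict singularity.**

Let $Y\subset X$ be an infinite-dimensional subspace. For every $n$ it contains a unit vector vanishing on $[1,n]$. This vector can be approximated by vectors of $X\cap c_{00}$ vanishing on $[1,n]$, because a dense linear subspace meets every closed finite-codimensional subspace densely.

Thus $X$ contains a normalized block sequence $(b_k)$ with $\operatorname{dist}(b_k,Y)\le2^{-k}$. Let $(x_k)$ be a normalized flat sequence in its span. Then $\operatorname{dist}(x_k,Y)\to0$, since the coefficients of each $x_k$ have modulus at most one. By (8), $T-\lambda\iota$ is not bounded below on $Y$. ∎

By (K), $\lambda(T)$ is the only scalar for which $T-\lambda(T)\iota$ is strictly singular. It follows that $\lambda$ is linear. On $\mathcal L(X)$ it is multiplicative and vanishes on compact operators. Also by (K), an operator $T\in\mathcal L(X)$ with $\lambda(T)\ne0$ is Fredholm.

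## 5. A subspace on which $\lambda$ is a limit of traces

### Words and rows

A *word* is a finite sequence $w$ of signs $\pm1$. Its length is $|w|$, and juxtaposition denotes concatenation.

For $|w|\ge2$, define the *colour* $\gamma(w)\in\{0,\dots,7\}$ by a fixed bijective encoding of the parity of $|w|$ together with the last two letters of $w$. Two words lie in the same *row* if they have the same length, have the same colour $\gamma$, and agree at every position congruent to $\gamma$ modulo $8$. Write $\rho(w)$ for the row of $w$.

For $n\ge2$, let $R_n$ be the set of rows of words of length $n$. Let $\Omega_n$ be the set of all functions $\omega:\{\pm1\}^n\to\{\pm1\}$, and put $N_n=|R_n||\Omega_n|$.

Fix a normalized flat sequence $(x_k)$ in $Z$. Choose finite intervals $\Delta_n$ and integers $k_n$ with
$$\Delta_2<\{k_2\}<\Delta_3<\{k_3\}<\cdots,\qquad\min\Delta_n\ge N_n,\qquad\xi_{k_n}=\xi_{n-1},$$
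such that $\Delta_n$ contains the supports of $N_n$ terms of $(x_k)$. Label these terms $x_{\rho,\omega}$, for $(\rho,\omega)\in R_n\times\Omega_n$. By (2),
$$\sum|\alpha_{\rho,\omega}|\le4\Big\|\sum\alpha_{\rho,\omega}x_{\rho,\omega}\Big\|,\tag{9}$$
where the sums are over $R_n\times\Omega_n$.

Choose functionals $x_{\rho,\omega}^*$ supported in $\operatorname{supp}x_{\rho,\omega}$ with $x_{\rho,\omega}^*(x_{\rho,\omega})=1$. For $|w|=n\ge2$ put
$$v_w=\frac1{|\Omega_n|}\sum_{\omega\in\Omega_n}\omega(w)\,x_{\rho(w),\omega},\qquad v_w^*=\sum_{\omega\in\Omega_n}\omega(w)\,x_{\rho(w),\omega}^*.$$
The functions $\omega\mapsto\omega(w)$ are orthonormal for the uniform probability on $\Omega_n$. Hence $v_u^*(v_w)=\delta_{uw}$. If a set $B$ of words is contained in one row, the triangle and Cauchy–Schwarz inequalities give, for all signs $\varepsilon_w$,
$$\Big\|\sum_{w\in B}\varepsilon_wv_w\Big\|\le\frac1{|\Omega_n|}\sum_\omega\Big|\sum_{w\in B}\varepsilon_w\omega(w)\Big|\le|B|^{1/2}.\tag{10}$$

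### The space $X$

For $|w|\ge1$ define
$$z_w=\sum_{a=\pm1}a\,v_{wa}+\sum_{a,b=\pm1}v_{wab},\qquad z_w^*=\frac12\sum_{a=\pm1}a\,v_{wa}^*.$$
Then $z_u^*(z_w)=\delta_{uw}$. Put
$$X=\overline{\operatorname{span}}\big(\{z_w:|w|\ge1\}\cup\{e_{k_n}:n\ge2\}\big)\subset Z.$$
Proposition 7 applies to $X$. Since $\|q\|\le1$ and the vectors $qe_{k_n}$ are dense in $B_E$, the restriction $q|_X$ is a quotient map onto $E$.

Let $\widetilde X$ be the closure of $X$ in $Z$ for the topology of coordinatewise convergence. We need two properties of this linear subspace. First,
$$z_w^*=\frac14\sum_{a,b}v_{wab}^*\qquad\text{on }\widetilde X.\tag{11}$$
Indeed, both sides are finitely supported, take the value $\delta_{uw}$ at $z_u$, and vanish at each $e_{k_n}$.

Second, if $B$ consists of words of length $n$ in pairwise different rows, then for all signs $\varepsilon_u$,
$$\Big|\sum_{u\in B}\varepsilon_uv_u^*(z)\Big|\le4\|z\|\qquad(z\in\widetilde X).\tag{12}$$
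To see this, note that $\Delta_nz$ lies in the finite-dimensional span of the $x_{\rho,\omega}$, $(\rho,\omega)\in R_n\times\Omega_n$. This holds on $X$ and passes to coordinatewise limits. Each $x^*_{\rho,\omega}$ occurs at most once in the sum, with coefficient $\pm1$. So (12) follows from (9).

For an operator $T:X\to\widetilde X$ and $n\ge1$, define the normalized trace
$$\beta_n(T)=2^{-n}\sum_{|w|=n}z_w^*(Tz_w).$$

**Proposition 8.** *There is an absolute constant $C$ such that every operator $T:X\to\widetilde X$ satisfies*
$$|\lambda(T)-\beta_n(T)|\le C\,2^{-n/16}\|T\|\qquad(n\ge1).$$

*Proof.* Fix $n\ge2$. Partition the words of length $n+1$ into *classes*. The class of $u$ consists of the words obtained by changing letters of $u$ at positions $t\le n-2$ with $t\equiv\gamma(u)\pmod8$. Such changes preserve the colour, so this is a partition. The words in a class $B$ lie in pairwise different rows, and
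$$|B|\ge2^{\lfloor(n-2)/8\rfloor}.$$

For arbitrary vectors $y_u\in X$, averaging over independent uniform signs gives
$$\sum_{u\in B}v_u^*(Ty_u)=\mathbb E_\varepsilon\Big(\sum_{u\in B}\varepsilon_uv_u^*\Big)\Big(T\sum_{u\in B}\varepsilon_uy_u\Big).$$
Apply (12) and sum over the classes. This yields
$$\Big|2^{-n-1}\sum_{|u|=n+1}v_u^*(Ty_u)\Big|\le4\max_{B,\varepsilon}\Big\|T\Big(\frac1{|B|}\sum_{u\in B}\varepsilon_uy_u\Big)\Big\|.\tag{13}$$

**The traces converge uniformly.** Write each word of length $n+1$ as $u=wab$, where $a,b$ are letters. The definition of $z_{wa}^*$ and identity (11) give, respectively,
$$\beta_n(T)=2^{-n-1}\sum_{u=wab}v_u^*\big(T(b\,z_{wa})\big),\qquad\beta_{n-1}(T)=2^{-n-1}\sum_{u=wab}v_u^*(Tz_w).\tag{14}$$
Thus $|\beta_n(T)-\beta_{n-1}(T)|$ is the left side of (13) for $y_{wab}=b\,z_{wa}-z_w$.

Expand this vector into twelve terms. The two terms involving $v_{wab}$ cancel, since $b^2=1$. Ten terms $\pm v_{ws}$ remain. Their signs and suffixes $s$ depend only on $(a,b)$, and they satisfy $1\le|s|\le3$ and $s\ne ab$. In each case
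$$\gamma(ws)\ne\gamma(wab),$$
because either the lengths have different parity or the last two letters differ.

Fix one of these suffixes $s$, and let $u=wab$ run through a class $B$. The letters $a,b$ and the last letter of $w$ stay fixed. So the words $ws$ are distinct and have a common colour $\gamma'\ne\gamma(u)$. They differ only at positions congruent to $\gamma(u)$, so they agree at all positions congruent to $\gamma'$. Hence they lie in one row. By (10),
$$\Big\|\sum_{u\in B}\varepsilon_uy_u\Big\|\le10|B|^{1/2}.$$
Now (13) gives
$$|\beta_n(T)-\beta_{n-1}(T)|\le40\cdot2^{-\lfloor(n-2)/8\rfloor/2}\|T\|.\tag{15}$$

**The limit is $\lambda(T)$.** Put $S=T-\lambda(T)\iota$, which also maps $X$ into $\widetilde X$. Since $\beta_n(\iota)=1$, we must show that $\beta_n(S)\to0$. By (13) and the first formula in (14),
$$|\beta_n(S)|\le4\|S\bar y_n\|$$
for a nonzero vector $\bar y_n\in X$ of the form $|B|^{-1}\sum_{wab\in B}\pm z_{wa}$.

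The vector $\bar y_n/6$ lies in the absolutely convex hull of those terms of the flat sequence $(x_k)$ that are supported in $\Delta_{n+1}\cup\Delta_{n+2}$. Therefore $(\bar y_{2n})$ and $(\bar y_{2n+1})$ are flat block sequences in $X$. By (8), $S\bar y_n\to0$.

Hence $\beta_n(T)\to\lambda(T)$, and summing (15) gives the stated rate. ∎

Each $\beta_n(T)$ depends on finitely many coordinates of finitely many vectors $Tz_w$. Proposition 8 therefore has the following consequence.

**Corollary 9.** *Let $(T_\alpha)$ be a bounded net in $\mathcal L(X,\widetilde X)$, and let $T\in\mathcal L(X,\widetilde X)$. If $T_\alpha x\to Tx$ coordinatewise for every $x\in X$, then $\lambda(T_\alpha)\to\lambda(T)$.*

Together with Proposition 7, this proves Theorem A(c).

## 6. Proof of Theorem A(a)

Let $V=X\times M$, where $M$ is a Fréchet–Montel space, possibly $\{0\}$. Identify $X$ with $X\times\{0\}$, and let $\pi$ be the projection of $V$ onto $X$ along $M$.

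Call an operator *Montel* if it maps bounded sets to relatively compact sets. Such operators form a two-sided ideal in $\mathcal L(V)$, and $\mathrm{Id}-\pi$ belongs to it.

For $T\in\mathcal L(V)$ put $T_X=\pi T|_X\in\mathcal L(X)$. Then $T-T_X\pi$ is Montel, and
$$(ST)_X-S_XT_X=\pi S(\mathrm{Id}-\pi)T|_X$$
is compact. Hence $\Lambda(T)=\lambda(T_X)$ is a unital multiplicative linear functional on $\mathcal L(V)$.

Let $T\in\mathcal L(V)$ be power bounded, and let $Y$ be the closure of $(\mathrm{Id}-T)V$. We first recall the elementary part of the mean ergodic theorem. We have
$$T_{[n]}(\mathrm{Id}-T)=(\mathrm{Id}-T)T_{[n]}=\frac{T-T^{n+1}}n\to0\quad\text{uniformly on bounded sets}.\tag{16}$$
By equicontinuity, $T_{[n]}y\to0$ for every $y\in Y$. Also $v-T_{[n]}v\in Y$ for every $v\in V$. So if $v_0$ is a cluster point of $(T_{[n]}v)$, then $Tv_0=v_0$ and $v-v_0\in Y$, whence $T_{[n]}v\to v_0$. Using equicontinuity again, we obtain:

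**(E)** If $(T_{[n]}v)_n$ is relatively compact for every $v$, then $T_{[n]}$ converges uniformly on compact sets to an operator $P$ with $TP=P$ and $(\mathrm{Id}-P)V\subset Y$.

**Case 1: $\Lambda(T)\ne1$.** Then $(\mathrm{Id}-T)_X$ is Fredholm. Let $R_0\in\mathcal L(X)$ be an inverse of it modulo finite-rank operators, and put $R=R_0\pi$. Both
$$K_1=\mathrm{Id}-R(\mathrm{Id}-T)\qquad\text{and}\qquad K_2=\mathrm{Id}-(\mathrm{Id}-T)R$$
are Montel. By (16), the sequence
$$T_{[n]}v=K_1T_{[n]}v+R(\mathrm{Id}-T)T_{[n]}v$$
is relatively compact for every $v$. By (E) and (16),
$$T_{[n]}=T_{[n]}K_2+T_{[n]}(\mathrm{Id}-T)R$$
converges uniformly on bounded sets.

**Case 2: $\Lambda(T)=1$.** Then $\Lambda(T_{[n]})=1$ for all $n$. Fix a free ultrafilter on $\mathbb N$, and let $P_0v$ be the coordinatewise limit of $\pi T_{[n]}v$ along it. By (Z1),
$$P_0v\in\widetilde X,\qquad\|P_0v\|\le\sup_n\|\pi T_{[n]}v\|.$$
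So $P_0:V\to\widetilde X$ is linear and continuous. It vanishes on $Y$.

Corollary 9 gives $\lambda(P_0|_X)=1$. Thus $P_0|_X$ is a strictly singular perturbation of the inclusion. By (K), it has closed range and finite-dimensional kernel. Consequently, a bounded subset of $X$ is relatively compact whenever its image under $P_0$ is.

Let $B\subset Y$ be bounded. Since $P_0$ vanishes on $Y$, the set
$$P_0\pi B=-P_0(\mathrm{Id}-\pi)B$$
is relatively compact. Hence $\pi B$ is relatively compact, and so is $B$. We have shown that every bounded subset of $Y$ is relatively compact.

For each $v$, the sequence $(v-T_{[n]}v)$ is bounded and lies in $Y$, so (E) applies. The operator $\mathrm{Id}-P$ takes values in $Y$ and is therefore Montel. It follows that
$$T_{[n]}-P=T_{[n]}(\mathrm{Id}-P)\to0$$
uniformly on bounded sets. ∎

For $E=c_0$, this already gives a non-reflexive counterexample to the Problem.

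## 7. The bidual, and consequences

**Proof of Theorem A(b).** Suppose $\dim E=d<\infty$. Let
$$N=\{\zeta\in Z^{**}:\zeta(e_n^*)=0\text{ for all }n\}.$$
By Goldstine's theorem and (Z1), $Z^{**}=Z\oplus N$.

We claim that $q^{**}$ is injective on $N$. Let $\zeta\in N$ with $q^{**}\zeta=0$, and let $\phi\in Z^*$. Since $E$ is finite-dimensional, Goldstine's theorem gives a bounded sequence $(y_k)$ in $c_{00}$ such that
$$y_k\to0\text{ coordinatewise},\qquad qy_k\to0,\qquad\phi(y_k)\to\zeta(\phi).$$
Some subsequence is either norm null or differs from a block sequence by a norm null sequence. By Lemma 6(b) it is weakly null, so $\zeta(\phi)=0$. Thus $\zeta=0$, and $\dim N\le d$.

Identify $X^{**}$ with the weak\* closure of $X$ in $Z^{**}$. Since $X^{**}\cap Z=X$, we get $\dim X^{**}/X\le\dim Z^{**}/Z\le d$.

Conversely, each $\xi\in B_E$ is the limit of a subsequence of $(qe_{k_n})$. A weak\* cluster point of the corresponding subsequence of $(e_{k_n})$ lies in $X^{**}\cap N$, and $q^{**}$ maps it to $\xi$. So $\dim(X^{**}\cap N)\ge d$. As $N\cap X=\{0\}$, we conclude that $\dim X^{**}/X=d$. ∎

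This completes the proof of Theorem A.

**Proof of Corollary B.** (i) Take $E=\mathbb K^d$. The dual of $X$ of order $2k$ is isomorphic to $X\times\mathbb K^{kd}$, so Theorem A(a) applies to it. If $T$ is power bounded on a dual of odd order, then the averages of $T^*$ converge in norm, and hence so do those of $T$.

(ii) Take for $E$ the James tree space [15], which is separable, does not contain $\ell_1$, and has non-separable dual. Then $E^*$ embeds in $X^*$.

(iii) Take $E=\mathbb K$ and $M=\mathscr S(\mathbb R^n)$. ∎

**Remark.** Every $C_0$-semigroup on the space $X$ of Theorem A is uniformly continuous. Indeed, if $A$ is its generator, then $n(n-A)^{-1}\to\mathrm{Id}$ strongly. By Theorem A(c), $(n-A)^{-1}$ is Fredholm for large $n$. Its range, the domain of $A$, is then both closed and dense, so $A$ is bounded. This is the Lotz property, recently studied for weakly compactly generated spaces in [4] by means of compact approximation properties and strictly singular operators. We record it as a by-product and claim no priority for it.
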